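# Topological Field Theories in Even Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a classification theorem for oriented topological field theories, in Atiyah's original sense, in every even dimension $n\ge4$. A complex theory whose state space on the sphere is a line is a finite homotopy theory: it is obtained from an invertible theory by a finite sum over fields. We do not assume extended locality, semisimplicity, or unitarity. In four dimensions it follows that every such theory is a finite gauge theory. The proof has parallels with Freed and Teleman's reconstruction of a field theory from the endomorphism algebra of a boundary condition.

---

Some topological field theories are defined by counting. Dijkgraaf–Witten theory counts principal bundles for a finite group, and its relatives count maps to a space with finite homotopy groups. Others, such as Chern–Simons theory, have a different origin. The question of which theories exist is as old as Atiyah's axioms [A]. In two dimensions the answer is given by commutative Frobenius algebras. We answer the question in all higher even dimensions for theories with a unique vacuum, and hence for all unitary theories: each one is defined by counting.

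Let $Z$ be a theory of dimension $n=2m\ge4$ with $\dim Z(S^{n-1})=1$. From $Z$ we construct a fibration $B\to BSO$ whose fiber has finite homotopy groups, concentrated in degrees below $m$. Theorem A in §1.2 expresses the partition function as a weighted sum, over lifts of the tangent bundle to $B$, of an invertible partition function. Theorem A′ identifies the entire theory and shows that these data are unique.

Our strategy has parallels with that of Freed and Teleman [FT]. They start with a boundary theory of a fully extended 3-dimensional theory and form its endomorphism algebra. Dimensional reduction shows that this algebra is finite semisimple, and bordism pictures give it a Frobenius property and a bimodule property. Nonvanishing then implies that the algebra recovers the bulk. We are given neither an extended theory nor a boundary theory. But an $(n-1)$-dimensional handlebody $N$ plays the role of a boundary condition for the reduction of $Z$ along $\partial N$. Its endomorphism algebra is the state space of the double of $N$, which Atiyah's axioms do supply. We prove analogous properties for these algebras. They turn out to be algebras of functions on fields (Theorem B in §1.3).

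The statements are in §1. In §2 we construct the algebras, and §3 contains the proofs. The four-dimensional case and its physical meaning are discussed in §4. A nonvanishing result is proved in Appendix A.

The closest earlier work is that of Reutter [R] and Reutter–Schommer-Pries [RS]; see Remark 1.5. Other related papers include [J, BDSV, Li, MW, LKW, LW, JF].

## 1. Background and statement of the main theorems

### 1.1. Atiyah theories and finite homotopy theories

Fix $n=2m\ge4$. Manifolds are smooth, compact, and oriented. A *theory* is a symmetric monoidal functor
$$Z\colon \mathrm{Bord}_n\longrightarrow \mathrm{Vect}_{\mathbb C}$$
on the ordinary category of closed $(n-1)$-manifolds and bordisms. It is *simple* if $\dim Z(S^{n-1})=1$.

We work with spaces over $BSO$. These are spaces with a stable oriented vector bundle, and maps between them are covered by bundle isomorphisms. Write $\mathrm{Map}(X,X')$ for the space of such maps and $[X,X']$ for its set of components. A manifold carries its stable tangent bundle. Cells, their boundary spheres, and wedges of spheres carry the trivial bundle.

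**Definition 1.1.** A *target* is a fibration $B\to BSO$ whose fiber $P$ is connected, has finite homotopy groups, and satisfies $\pi_iP=0$ for $i\ge m$. The *space of fields* on a finite complex $X$ over $BSO$ is $\Phi(X)=\mathrm{Map}(X,B)$. The *weight* of $\varphi\in[X,B]$ is
$$h(X,\varphi)=\prod_{i\ge1}\bigl|\pi_i(\Phi(X),\varphi)\bigr|^{(-1)^i}.$$

Let $\Omega^B_*$ denote the bordism groups of manifolds equipped with a field. Choose $\lambda\in\mathbb C^\times$ and a homomorphism $\beta\colon\Omega_n^B\to\mathbb C^\times$. There is an invertible theory $\alpha$ of manifolds with a field, valued in super lines, whose partition function is
$$\alpha(M,\varphi)=\lambda^{\chi(M)}\beta(M,\varphi). \tag{1.2}$$
It is determined up to isomorphism by this partition function [FH, RS].

The *finite homotopy theory* $Z'=Z_{B,\alpha}$ is the sum of $\alpha$ over fields [DW, Q, FHLT, RS]. It takes values in super vector spaces and has the following description.

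For a closed $(n-1)$-manifold $Y$, the theory $\alpha$ defines a flat line bundle over $\Phi(Y)$. Let $Z'(Y,\psi)$ be its space of flat sections over the component $\psi$. This is a super line or zero, and $Z'(Y)=\bigoplus_\psi Z'(Y,\psi)$.

For a bordism $M\colon Y_0\to Y_1$ we have $Z'(M)=\sum_{\varphi\in[M,B]}Z'(M,\varphi)$. If $\varphi$ restricts to $\psi_i$ on $Y_i$, then
$$Z'(M,\varphi)=\frac{h(M,\varphi)}{h(Y_1,\psi_1)}\,\alpha(M,\varphi)\colon\ Z'(Y_0,\psi_0)\longrightarrow Z'(Y_1,\psi_1) \tag{1.3}$$
when both spaces are nonzero, and $Z'(M,\varphi)=0$ otherwise. The gluing law holds component by component:
$$Z'(M_2,\varphi_2)\,Z'(M_1,\varphi_1)=\sum_{\varphi|_{M_1}=\varphi_1,\ \varphi|_{M_2}=\varphi_2}Z'(M_2\circ M_1,\varphi). \tag{1.4}$$

### 1.2. The classification

**Theorem A.** *Let $Z$ be a simple theory of even dimension $n\ge4$. Then there exist a target $B$, a number $\lambda\in\mathbb C^\times$, and a homomorphism $\beta\colon\Omega_n^B\to\mathbb C^\times$ such that*
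$$Z(M)=\lambda^{\chi(M)}\sum_{\varphi\in[M,B]}h(M,\varphi)\,\beta(M,\varphi)$$
*for every closed $n$-manifold $M$.*

The data that we construct also account for the state spaces and operators.

**Theorem A′.** *Every simple theory of even dimension $n\ge4$ is isomorphic, as a symmetric monoidal functor, to a finite homotopy theory $Z_{B,\alpha}$. The pair $(B,\alpha)$ is unique up to equivalence over $BSO$.*

These are proved in §3.2 and §3.3.

**Remark 1.5.**

1. Conversely, $Z_{B,\alpha}(S^{n-1})$ is always a line. So simple theories are classified by the pairs $(B,\alpha)$ for which the state spaces of $Z_{B,\alpha}$ are purely even.

2. If the algebra $Z(S^{n-1})$ is semisimple, then $Z$ is a direct sum of simple theories [S], and Theorem A′ applies to each summand. This covers all unitary theories. We make no claim when $Z(S^{n-1})$ has nilpotents, nor in odd dimensions.

3. The papers [R, RS] assume that certain algebras attached to a theory are semisimple, and deduce that its partition function is a stable diffeomorphism invariant. It is also shown in [RS] that finite homotopy theories detect stable diffeomorphism among manifolds satisfying a finiteness condition. Those results describe which manifolds can be distinguished. Theorem A′ determines the theories themselves, and semisimplicity becomes a conclusion.

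4. Juhász [J] presents $\mathrm{Bord}_n$ by generators and relations, and derives an algebraic description of theories for $n=3$. McNamara–Wang [MW] show that a unitary theory is determined by its partition function. The classifications in [BDSV, Li, JF] start from extended theories or from higher categories of operators. So does a surgery-theoretic classification of semisimple extended theories announced in lectures by Johnson-Freyd and Reutter. To our knowledge, the classification under Atiyah's axioms alone was open even for unitary theories in dimension four.

### 1.3. A characterization of the operator algebras

Call an $n$-manifold *thin* if it is built from handles of index at most $m-1$. For thin $U$ we will see in §2.2 that $Z(\partial U)$ is a commutative algebra, and that embeddings of thin manifolds induce algebra maps. The following is the first step toward Theorem A.

**Theorem B.** *Let $Z$ be a simple theory of even dimension $n\ge4$. There is a target $B$ such that for every thin $U$ the algebra $Z(\partial U)$ is isomorphic to the algebra of functions on the finite set $[U,B]$. The isomorphisms are natural for embeddings.*

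## 2. Preliminaries

From now on $Z$ is a simple theory.

### 2.1. Thin manifolds

**Lemma 2.1.** *Let $U$ be thin and let $M$ be an $n$-manifold. The map from the space of orientation-preserving embeddings $U\to\operatorname{int}M$ to $\mathrm{Map}(U,M)$ is bijective on $\pi_0$ and surjective on $\pi_1$.*

*Proof.* By immersion theory [P], the space of immersions is equivalent to the space of bundle maps $TU\to TM$. The manifold $U$ has a spine of dimension at most $m-1$, and $BSO(n)\to BSO$ is $n$-connected. So passing to stable bundle maps does not change $\pi_0$ or $\pi_1$.

Since $2(m-1)+1<n$, a generic immersion is injective on the spine, and so is each member of a generic path of immersions. They are then embeddings on a neighborhood of the spine, and $U$ can be shrunk into that neighborhood. ∎

A *small complex* is a finite complex over $BSO$ of dimension at most $m-1$. Attaching one handle for each cell produces an equivalent thin manifold, called a *thickening*. By Lemma 2.1, the homotopy category of small complexes is equivalent to the category of thin manifolds and isotopy classes of embeddings.

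### 2.2. Endomorphism algebras

For thin $U$ put $W(U)=Z(\partial U)$. Given an embedding $U\subset \operatorname{int}M$ and $w\in W(U)$, define the *insertion*
$$Z(M;w)=Z(M\setminus\operatorname{int}U)(w)\ \in Z(\partial M).$$
It depends only on the isotopy class of the embedding. Taking $M$ thin, we see that $W$ is a functor on the homotopy category of small complexes. We write $f_*$ for the map induced by $f$.

This functor is symmetric monoidal, and disjoint union is the coproduct of its domain. So the fold map $K\amalg K\to K$ makes $W(K)$ a finite dimensional commutative algebra, and every $f_*$ is an algebra map. The unit of $W(U)$ is $Z(U)$. Simplicity says that $W(\mathrm{pt})=\mathbb C$.

**Remark 2.2.** A thickening can be chosen in the form $U=N\times[0,1]$. Then $\partial U$ is the double of $N$, and the product on $W(U)$ is given by stacking. Thus $W(U)$ is the analog, for the morphism $N\colon\emptyset\to\partial N$, of the internal endomorphism algebra used in [FT].

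For a finite complex $X$ over $BSO$ of any dimension, set
$$W(X)=\operatorname*{colim}_{K\to X}W(K),$$
the colimit over homotopy classes of maps from small complexes. It is a commutative algebra under disjoint union of representatives. We will use three facts.

- $W(X\amalg X')=W(X)\otimes W(X')$.
- An $m$-connected map induces a bijection on $[K,-]$ for small $K$, hence an isomorphism on $W$.
- If $K$ is the $(m-1)$-skeleton of $X$, then $W(K)\to W(X)$ is onto, by cellular approximation.

By Lemma 2.1, the insertion $Z(M;y)$ is defined for every $y\in W(M)$. If $M$ is a bordism we view it as an operator. The gluing law for $Z$ gives
$$Z(M_2;y_2)\,Z(M_1;y_1)=Z(M_2\circ M_1;\,y_1y_2). \tag{2.3}$$
Here and below we omit the maps induced by inclusions.

Let $DU=\partial(U\times[0,1])=U\cup(-U)$ be the double of a thin manifold, and put $\mu(w)=Z(DU;w)$. The two halves of $DU$ both map to $U\times[0,1]$ by equivalences over $BSO$. Let $r\colon U\to -U$ be the resulting equivalence.

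**Lemma 2.4 (Frobenius property).** *The number $\mu(ww')$ is the duality pairing of $w\in Z(\partial U)$ with $r_*w'\in Z(-\partial U)$. In particular, the form $\mu(ww')$ is nondegenerate.*

*Proof.* The map $DU\to U\times[0,1]$ is $m$-connected. Hence the inclusion $U\to DU$ is homotopic to $r$ followed by the inclusion of $-U$. Insert $w$ in one half and $r_*w'$ in the other. What remains of $DU$ is a cylinder on $\partial U$. ∎

### 2.3. Surgery and adjoints

Let $1\le j\le m$, and let $s\colon S^{j-1}\to M$ be a map over $BSO$ to an $n$-manifold. Deform $s$ to an embedding of $S^{j-1}\times D^{n-j+1}$ in the interior, and let $M^s$ be the result of surgery. The trace of the surgery is equivalent to $M\cup_se^j$. By Lemma 2.1 and isotopy extension, different choices give diffeomorphic traces, compatibly with this equivalence.

The trace is obtained from $M^s$ by attaching a cell of dimension $n+1-j\ge m+1$. Therefore
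$$W(M^s)=W(M\cup_se^j).$$
If $U$ is a thickening of $K$ and $s\colon S^{j-1}\to K$, define
$$E_s\colon W(K\cup_se^j)\to W(K),\qquad E_s(w)=Z(U^s;w).$$

**Lemma 2.5 (Bimodule property).** *Let $K$ be small, let $s\colon S^{j-1}\to K$, and let $w\in W(K\cup_se^j)$.*

1. *For a map $f\colon K\to M$ to an $n$-manifold and $y\in W(M)$, we have $Z(M^{fs};\,y\,f_*w)=Z(M;\,y\,f_*E_sw)$.*
2. *For a map $f\colon K\to L$ of small complexes and $y\in W(L)$, we have $E_{fs}(y\,f_*w)=y\,f_*E_sw$.*
3. *If two cells of dimension at most $m-1$ are attached to $K$ by $s$ and $s'$, then $E_sE_{s'}=E_{s'}E_s$.*
4. *If $j\le m-1$, the form $(w,w')\mapsto\mu(E_s(ww'))$ on $W(K\cup_se^j)$ is nondegenerate.*

*Proof.* For (1), represent $f$ by an embedding of $U$, and represent $y$ away from its image. Then $M^{fs}=(M\setminus \operatorname{int}U)\cup U^s$, and the formula is the gluing law. Part (2) is the case in which $M$ is thin.

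For (3), apply (1) with $M=U^s$. It shows that $E_sE_{s'}$ is insertion in the manifold obtained from $U$ by both surgeries. This description is symmetric in $s$ and $s'$.

For (4), apply (1) with $M=DU$ to get $\mu(E_sw)=Z((DU)^s;w)$. The manifold $(DU)^s$ is the double of a thickening of $K\cup_se^j$, so Lemma 2.4 applies. ∎

For $0\le j\le m-1$ define
$$\delta_j=E_{\mathrm{id}}(1)=Z(D^{j+1}\times S^{n-j-1})\in W(S^j).$$
Let $e_j\in\mathbb C$ be its image under $S^j\to\mathrm{pt}$. A special case of Lemma 2.5(1) is
$$Z(M^s;y)=Z(M;\,y\,s_*\delta_{j-1}),\qquad y\in W(M). \tag{2.6}$$
The left side depends only on the image of $y$ in $W(M\cup_se^j)$. So for maps $f,g\colon L\to K$ of small complexes and $t\colon S^j\to K$ with $j\le m-1$,
$$f\simeq g\ \text{ in }K\cup_te^{j+1}\quad\Longrightarrow\quad (f_*w)(t_*\delta_j)=(g_*w)(t_*\delta_j)\ \text{ for all }w\in W(L). \tag{2.7}$$

**Remark 2.8 (Cancellation).** Suppose that $j\le m-1$ and $s$ is constant, so that the trace is $M\vee S^j$. Let $t\colon S^j\to M\vee S^j$ be the product of a sphere in $M$ with the new sphere or its inverse. Then $t$ is represented in $M^s$ by a map which meets the belt sphere once, transversally. This persists when we perturb it to an embedding. So the two handles cancel: the composite trace is $M\times[0,1]$, and $(M^s)^t\cong M$ relative to the boundary.

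The following is proved in Appendix A.

**Proposition 2.9.** *$e_j\ne0$ for $0\le j\le m-1$.*

### 2.4. Dimensional reduction

Let $K$ be small, let $1\le j\le m-1$, and let $s\colon S^{j-1}\to K$. Write $K^{(k)}$ for the result of attaching $k$ cells to $K$, all by the map $s$.

**Lemma 2.10.** *There is a constant $C$ such that $\dim W(K^{(k)})\le C^k$ for all $k\ge1$.*

*Proof.* Let $U$ thicken $K$, and represent $s$ by $S^{j-1}\times D^{n-j}\subset\partial U$. The boundary $Y_k$ of a thickening of $K^{(k)}$ is obtained from $\partial U$ by surgery on $k$ parallel spheres. Place these over $k$ concentric shells of $D^{n-j}$.

Then $Y_k$ is a composite of two fixed bordisms and $k$ copies of a fixed bordism $Q$ from $S^{j-1}\times S^{n-j-1}$ to itself. Hence $\dim Z(Y_k)=Z(Y_k\times S^1)$ is a fixed matrix coefficient of $Z(Q\times S^1)^k$. ∎

## 3. Proofs

### 3.1. Proof of Theorem B

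We first prove semisimplicity. The idea of turning a nilpotent element into superexponential growth is due to Etingof–Penneys [EP].

**Proposition 3.1.** *For every small complex $K$, the algebra $W(K)$ is semisimple.*

*Proof.* We induct on the number of cells. A new $0$-cell does not change $W$. So suppose that $W(K)$ is semisimple and that $W(K\cup_se^j)$ is not, where $1\le j\le m-1$. The latter algebra then has a nonzero element of square zero. By Lemma 2.5(4), some multiple $w$ of that element satisfies
$$w^2=0,\qquad E_sw\ne0.$$

Let $w_a\in W(K^{(k)})$ be the image of $w$ under the inclusion which uses the $a$th cell. Remove the cells one at a time with the maps $E_s$. By Lemma 2.5(2), this sends $w_1\cdots w_k$ to $(E_sw)^k$, which is nonzero since $W(K)$ has no nilpotents. Thus $w_1\cdots w_k\neq0$.

The $a$th and $b$th cells together define a map $S^j\to K^{(k)}$. Let $\delta_{ab}$ be the image of $\delta_j$ under this map. Then $\delta_{aa}=e_j$. Coning off this sphere makes the $a$th and $b$th inclusions homotopic, so (2.7) gives
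$$\delta_{ab}\,w_aw_b=\delta_{ab}\,w_a^2=0.$$

For each self-map $g$ of $\{1,\dots,k\}$ put
$$v_g=\prod_{a=1}^kw_a\,\delta_{k+a,\,g(a)}\ \in W(K^{(2k)}).$$
Let $q_g\colon K^{(2k)}\to K^{(k)}$ be the retraction which folds the $(k+a)$th cell onto the $g(a)$th. Then
$$(q_{g'})_*v_g=w_1\cdots w_k\prod_{a=1}^k\delta_{g'(a),\,g(a)}.$$
This vanishes if $g'\ne g$. If $g'=g$ it equals $e_j^k\,w_1\cdots w_k$, which is nonzero by Proposition 2.9. So the $k^k$ elements $v_g$ are linearly independent. For large $k$ this contradicts Lemma 2.10. ∎

It follows that for every finite complex $X$, the algebra $W(X)$ consists of the functions on a finite set $F(X)$. The functor $F$ is contravariant, and
$$F(X)=\lim_{K\to X}F(K).$$
Let $p_u$ be the idempotent supported at $u\in F(X)$.

We now represent $F$ by the method of Brown [B]. A related reconstruction of a target from idempotents appears, for graph parameters, in [FLS].

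Let $T$ be an $(n+1)$-manifold built from handles of index at most $m$. Then $\partial T\to T$ is $m$-connected, so $F(\partial T)=F(T)$. Call $u\in F(T)$ *admissible* if $Z(\partial T;p_u)\ne0$. Disjoint unions of admissible points are admissible. By Lemma 2.4, every point of $F(U\times[0,1])$ is admissible when $U$ is thin.

**Lemma 3.2.** *Let $u\in F(T)$ be admissible. Let $f,g\colon K\to T$ be maps from a small complex with $f^*u=g^*u$. Then $T$ is contained in a manifold $T'$ of the same kind, in which $f\simeq g$, and $u$ extends to an admissible $u'\in F(T')$.*

*Proof.* Let $U$ thicken $K$. Represent $f$ and $gr^{-1}$ by disjoint embeddings of $U$ and $-U$ in $\partial T$. Form $T'$ by attaching the two ends of $U\times[0,1]$ along them. This adds handles of index at most $m$, and it makes $f$ and $g$ homotopic.

The boundary $\partial T'$ is obtained from $\partial T$ by replacing $U\amalg(-U)$ with a cylinder on $\partial U$. The value of $Z$ on this cylinder is the coevaluation. By Lemma 2.4 it equals
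$$\sum_{x\in F(K)}\mu(p_x)^{-1}\,p_x\otimes r_*p_x.$$
Represent $p_u$ away from the two embeddings, and put $x_0=f^*u=g^*u$. Then
$$Z(\partial T';p_u)=\sum_x\mu(p_x)^{-1}Z\bigl(\partial T;\,p_u\,(f_*p_x)(g_*p_x)\bigr)=\mu(p_{x_0})^{-1}Z(\partial T;p_u)\neq0.$$
In $W(T')$, the element $p_u$ is the sum of the $p_{u'}$ over all extensions $u'$ of $u$. One of these extensions must be admissible. ∎

*Proof of Theorem B.* There are countably many small complexes up to equivalence, and each set $[K,T]$ is countable. So by a diagonal enumeration we can build a sequence $T_1\subset T_2\subset\cdots$, with compatible admissible points $u_i$, which has two properties.

- Every $x\in F(K)$, for every small $K$, is pulled back from some $u_i$. To arrange this, add a disjoint copy of $U\times[0,1]$.
- Any two maps $f,g\colon K\to T_i$ with $f^*u_i=g^*u_i$ become homotopic at a later stage. To arrange this, use Lemma 3.2.

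Let $T_\infty$ be the mapping telescope. Pullback of the $u_i$ is then a natural bijection $[K,T_\infty]\to F(K)$ for small $K$.

Take the Moore–Postnikov factorization $T_\infty\to B\to BSO$ in which the first map is $m$-connected and the fiber $P$ of the second has $\pi_iP=0$ for $i\ge m$. Then $[K,B]\cong F(K)$, naturally in small $K$.

It remains to show that $B$ is a target. If $K$ carries the trivial bundle, then $[K,B]$ is the set of free homotopy classes of maps $K\to P$. Taking $K=\mathrm{pt}$ shows that $P$ is connected.

Taking $K$ to be a wedge of $2k$ circles and using Lemma 2.10, we find that $\pi_1P$ has at most $C^{2k}$ conjugacy classes of $2k$-tuples. An infinite group has at least $k^k$ such classes: choose $k$ distinct entries, then choose each remaining entry from among them. So $\pi_1P$ is finite.

Finally, for $2\le j\le m-1$ the finite group $\pi_1P$ acts on $\pi_jP$ with the finite set of orbits $F(S^j)$. So $\pi_jP$ is finite. ∎

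### 3.2. Proof of Theorem A

**Lemma 3.3.** *For every finite complex $X$ over $BSO$, the natural map $[X,B]\to F(X)$ is bijective.*

*Proof.* Let $K$ be the $(m-1)$-skeleton. The set $F(X)$ injects into $F(K)=[K,B]$, because $W(K)\to W(X)$ is onto. The set $[X,B]$ also injects into $[K,B]$, because $\pi_iP=0$ for $i\ge m$. We must show that for $u\in F(X)$, the field $u|_K$ extends over $X$.

On the attaching sphere of an $m$-cell, $u$ is pulled back from the disk, which is equivalent to a small complex. So the field extends over that cell. There are no obstructions on higher cells. ∎

For a bordism $M$ and $\varphi\in[M,B]$ define
$$Z(M,\varphi)=Z(M;p_\varphi).$$
These operators sum to $Z(M)$ and are multiplicative under disjoint union. By (2.3) they satisfy the gluing law (1.4). For closed $M$ put
$$a(M,\varphi)=Z(M,\varphi)/h(M,\varphi).$$
We must show that $a$ has the form (1.2). As in [Kr, RS], we compare bordant manifolds by surgeries below the middle dimension.

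Let $s\colon S^{j-1}\to M$ with $1\le j\le m$. Attaching a cell of dimension at least $m+1$ does not change the space of fields, so $\Phi(M^s)\simeq\Phi(M\cup_se^j)$. We say that a field $\varphi'$ on $M^s$ *lies over* $\varphi$ if the corresponding field on the trace restricts to $\varphi$ on $M$. Define
$$|\Omega^jP|=\prod_{i\ge0}|\pi_{i+j}P|^{(-1)^i},\qquad c_j=\frac{e_{j-1}}{|\Omega^jP|}\ \neq 0.$$

**Lemma 3.4.** *Suppose that some field on $M^s$ lies over $\varphi$. Then the mean of $a(M^s,\varphi')$ over all such fields $\varphi'$, with weights $h(M^s,\varphi')$, is $c_j\,a(M,\varphi)$.*

*Proof.* The field $s^*\varphi$ is pulled back from a point, so the value of the function $\delta_{j-1}$ on it is $e_{j-1}$. Formula (2.6) with $y=p_\varphi$ gives
$$\sum_{\varphi'}Z(M^s,\varphi')=e_{j-1}\,Z(M,\varphi).$$
The fiber of $\Phi(M\cup_se^j)\to\Phi(M)$ over $\varphi$ is equivalent to $\Omega^jP$. Its long exact homotopy sequence gives
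$$\sum_{\varphi'}h(M^s,\varphi')=|\Omega^jP|\,h(M,\varphi).$$
Divide the first equation by the second. ∎

We next remove the averaging. Let $\widetilde M$ be the homotopy fiber of $M\to BSO$. A field on $M$ induces a map $\widetilde M\to P$. Call $(M,\varphi)$ *full* if $M$ is closed and connected and this map is onto on all homotopy groups.

For an example, take a wedge of spheres with one summand for each element of $\pi_1P,\dots,\pi_{m-1}P$, and give it the tautological field. The double of its thickening is a full pair $(N,\nu)$. By Lemma 2.4, $a(N,\nu)\neq0$.

**Lemma 3.5.** *Let $(M,\varphi)$ be full, let $s\colon S^{j-1}\to M$ with $1\le j\le m$, and let $\varphi'$ lie over $\varphi$. Then $(M^s,\varphi')$ is full, and*
$$a(M^s,\varphi')=c_j\,a(M,\varphi).$$
*Furthermore, $c_jc_{j+1}=1$ for $1\le j\le m-1$.*

*Proof.* The trace contains $M$, and $M^s$ maps to it by an $m$-connected map. This proves fullness.

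We prove the formula by downward induction on $j$. If $j=m$, then $\Omega^jP$ is contractible. So $\varphi'$ is unique and Lemma 3.4 applies.

Now let $j<m$, and suppose first that $s$ is null-homotopic. The trace is then $M\vee S^j$, and $\varphi'$ restricts on the new sphere $x$ to an element of $\pi_jP$. By fullness this element is the image of some $\gamma\in\pi_j\widetilde M$. Put $t=\gamma^{-1}x$. Then $t^*\varphi'$ is trivial, so some field $\varphi''$ on $(M^s)^t$ lies over $\varphi'$.

By Remark 2.8 the composite trace is a product. Hence $((M^s)^t,\varphi'')$ is diffeomorphic to $(M,\varphi)$. The inductive hypothesis, applied to the surgery on $t$, gives
$$a(M,\varphi)=c_{j+1}\,a(M^s,\varphi'). \tag{3.6}$$

For general $s$, let $\varphi_1'$ and $\varphi_2'$ both lie over $\varphi$. Represent them as extensions of a single field on $M$. Together they define a field on $M\cup_se^j\cup_se^j$. This gives a field $\varphi''$ on the manifold $M''$ obtained by surgery on two parallel copies of $s$.

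After either surgery, the remaining copy of $s$ is null-homotopic. So (3.6) applies in two ways:
$$a(M^s,\varphi'_1)=c_{j+1}\,a(M'',\varphi'')=a(M^s,\varphi'_2).$$
Thus all terms of the mean in Lemma 3.4 are equal, which proves the formula. Comparing it with (3.6) for the pair $(N,\nu)$ gives $c_jc_{j+1}=1$. ∎

*Proof of Theorem A.* Choose $\lambda$ with $\lambda^{-2}=c_1$, so that $c_j=\lambda^{2(-1)^j}$. Put
$$\beta(M,\varphi)=\lambda^{-\chi(M)}a(M,\varphi).$$
Since $n$ is even, $\chi(M^s)=\chi(M)+2(-1)^j$. So Lemmas 3.4 and 3.5 hold for $\beta$ with each $c_j$ replaced by $1$.

Suppose two full pairs are bordant. Since $P$ is connected, we may take connected sums to make the bordism connected. Give it a handle decomposition, ordered by index, with no handles of index $0$ or $n+1$. Consider the level set between the handles of index $m$ and those of index $m+1$. Because $n+1=2m+1$, it is reached from either end by attaching handles of index between $1$ and $m$. By Lemma 3.5, $\beta$ takes the same value at the two ends.

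Now let $(M,\varphi)$ be any closed pair. Join each component of $M$ to $N$ by a $1$-handle. For every extension of the field, the result is full and is bordant to $(M,\varphi)\amalg(N,\nu)$. So $\beta$ takes a single value on all these pairs, and that value depends only on the bordism class of $(M,\varphi)$. By repeated use of Lemma 3.4, the value is $\beta(M,\varphi)\beta(N,\nu)$.

Since $\beta(N,\nu)\ne0$, we conclude that $\beta$ is a bordism invariant. It is multiplicative and $\beta(\emptyset)=1$, so it is a homomorphism $\Omega^B_n\to\mathbb C^\times$. We have proved that for closed $M$,
$$Z(M,\varphi)=h(M,\varphi)\,\lambda^{\chi(M)}\beta(M,\varphi). \tag{3.7}$$
Now sum over $\varphi$. ∎

### 3.3. Proof of Theorem A′

*Existence.* Let $B,\lambda,\beta$ be as above, and put $Z'=Z_{B,\alpha}$. By (1.4) the operators $Z(Y\times[0,1],\psi)$ are orthogonal idempotents which sum to the identity. Let $Z(Y,\psi)$ denote their images. Then $Z(M,\varphi)$ is a map between the summands labeled by the restrictions of $\varphi$.

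In either theory, the supertrace of a composite of the operators attached to pairs $(M,\varphi)$ is a sum of values on closed pairs, by (1.4). By (3.7), these supertraces agree for $Z$ and $Z'$. In particular,
$$\dim Z(Y,\psi)=\operatorname{sdim}Z'(Y,\psi)\in\{0,1,-1\}.$$
So for each pair $y=(Y,\psi)$, either both spaces vanish or both are even lines. In the second case call $y$ *live*, and put
$$L(y)=\operatorname{Hom}\bigl(Z'(y),Z(y)\bigr).$$

Let $f\colon y_0\to y_1$ be a bordism with a field, where $y_0$ and $y_1$ are live. By (1.3), $Z'(f)$ is invertible. Define
$$L(f)\colon L(y_0)\to L(y_1),\qquad\theta\mapsto Z(f)\,\theta\,Z'(f)^{-1}.$$
Since bordism is a symmetric relation, there is some $g\colon y_1\to y_0$. The scalars $Z(g)Z(f)$ and $Z'(g)Z'(f)$ are traces, so they are equal. Thus $L(g)L(f)=1$. As this holds for all $f$ with a fixed $g$, the map $L(f)$ is an isomorphism which depends only on $y_0$ and $y_1$. By (1.4) these isomorphisms are compatible with composition.

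Let $A\subset\Omega^B_{n-1}$ be the set of classes of live pairs. It is closed under sums. It is closed under negatives because the pairing of $Z(Y)$ with $Z(-Y)$ is nondegenerate. The previous paragraph attaches a line $L_c$ to each $c\in A$, and disjoint union gives associative products $L_c\otimes L_{c'}\to L_{c+c'}$. These products are commutative, since both theories send the exchange of two components to the flip of even lines.

The nonzero vectors in the lines $L_c$ therefore form an abelian extension of $A$ by $\mathbb C^\times$. The extension splits, because $\mathbb C^\times$ is divisible. A splitting is a family of isomorphisms $Z'(y)\to Z(y)$ compatible with bordisms and with disjoint unions. Summing over fields gives an isomorphism $Z'\cong Z$ of symmetric monoidal functors.

*Uniqueness.* Suppose $Z\cong Z''=Z_{B'',\alpha''}$, where $B''$ is a target with fiber $P''$. For thin $U$, restriction $\mathrm{Map}(U,B'')\to\mathrm{Map}(\partial U,B'')$ is an equivalence, and $\alpha''(U,-)$ trivializes the flat line bundle. So the vectors $Z''(U,\varphi)$ form a basis of $Z''(\partial U)$.

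By (1.4), inserting $Z''(U,\varphi)$ in a manifold selects the fields which restrict to $\varphi$ on $U$. Hence these vectors are the primitive idempotents, and $F(K)\cong[K,B'']$ naturally in small $K$. The proof of Lemma 3.3 extends this bijection to all finite complexes, and under it $Z(M,\varphi)=Z''(M,\varphi)$.

The points $u_i\in F(T_i)$ now define a map $T_\infty\to B''$. It factors through a map $B\to B''$ which is bijective on $[K,-]$ for small $K$. Testing with wedges of circles shows that $\pi_1P\to\pi_1P''$ is bijective on conjugacy classes of tuples. It is therefore an isomorphism of finite groups. Testing with $S^j$ shows that the equivariant homomorphism $\pi_jP\to\pi_jP''$ is bijective on orbits, so it too is an isomorphism.

Thus $B\simeq B''$ over $BSO$. By (3.7), $\alpha$ and $\alpha''$ have the same partition function, so they are isomorphic. ∎

## 4. Application to physics

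A gapped phase of matter in $3+1$ dimensions is expected to be described at long distances by a 4-dimensional topological field theory. Lan–Kong–Wen [LKW] and Lan–Wen [LW] argued that such a phase is a gauge theory for a finite group, possibly with an emergent fermion. Johnson-Freyd [JF] gave a mathematical treatment in which the extended operators are assumed to form a fusion higher category. We do not address the passage from a lattice system to a field theory. But once a field theory is granted, no assumption on extended operators is needed.

For a finite group $G$ and a central element $z$ with $z^2=1$, write $\mathrm{Spin}\times_zG$ for the quotient of $\mathrm{Spin}\times G$ by $(-1,z)$. If $z=1$, this group is $SO\times G$.

**Corollary 4.1.** *Every simple 4-dimensional theory $Z$ is isomorphic to $Z_{B,\alpha}$ with $B=B(\mathrm{Spin}\times_zG)$, for a pair $(G,z)$ which is unique up to isomorphism. We have $z=1$ if and only if $Z(\mathbb{CP}^2)\ne0$. In that case there are $\lambda,\kappa\in\mathbb C^\times$ and $\omega\in H^4(G;\mathbb C^\times)$ such that*
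$$Z(M)=\frac{\lambda^{\chi(M)}\,\kappa^{\operatorname{sign}(M)}}{|G|}\sum_{\rho\colon\pi_1M\to G}\langle\rho^*\omega,[M]\rangle$$
*for every closed connected $M$.*

*Proof.* Here $m=2$, so $P=BG$ for a finite group $G$. Since $BSO$ is simply connected, fibrations over it with fiber $BG$ are classified, up to automorphisms of $G$, by
$$H^2\bigl(BSO;\mathrm{Center}(G)\bigr)=\operatorname{Hom}\bigl(\mathbb Z/2,\mathrm{Center}(G)\bigr).$$
The element $z$ corresponds to $B(\mathrm{Spin}\times_zG)$.

If $z\neq1$, a simply connected manifold which carries a field is spin, so $Z(\mathbb{CP}^2)=0$. If $z=1$, the formula follows from Theorem A and the isomorphism $\Omega_4^{SO}(BG)\cong\mathbb Z\oplus H_4(G;\mathbb Z)$. It shows that $Z(\mathbb{CP}^2)\ne0$. ∎

In physical terms, the point particles are the representations of $G$, and the fermions are those on which $z$ acts by $-1$. So the single number $Z(\mathbb{CP}^2)$ decides whether there is an emergent fermion.

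## Appendix A. Nonvanishing

We prove Proposition 2.9, using only the other results of §2 and two known theorems.

**Theorem A.1** (Etingof–Penneys [EP, §1], using Deligne [D]). *Let $\mathcal S$ be a Cauchy complete, $\mathbb C$-linear, rigid symmetric monoidal category with finite dimensional morphism spaces and $\operatorname{End}(\mathbf 1)=\mathbb C$. Suppose each object $X$ satisfies $\dim\operatorname{End}(X^{\otimes k})<k!$ for some $k$. Then there is a linear symmetric monoidal functor from $\mathcal S$ to finite dimensional super vector spaces.*

The functor is semisimplification followed by a fiber functor. It need not be faithful.

**Theorem A.2** (Kostant [Ko]). *A finite dimensional cocommutative Hopf superalgebra over $\mathbb C$ has the form $\mathbb C\Gamma\ltimes\Lambda V$, where $\Gamma$ is a finite group and $V$ is a purely odd representation of $\Gamma$.*

*Proof of Proposition 2.9.* Apply (2.6) to a $0$-sphere in $S^n$. It gives
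$$e_0\,Z(S^n)=Z(S^1\times S^{n-1})=\dim Z(S^{n-1})=1,$$
so $e_0\ne0$. Now let $1\le j\le m-1$ and assume $e_{j-1}\ne0$.

*A calculus of integrals.* Let $A_k$ be the value of $W$ on a wedge of $k$ copies of $S^j$. A homomorphism of free groups gives a map between wedges of circles. By suspension it gives a map between wedges of $j$-spheres, and hence an algebra map $A_k\to A_l$. We write elements of $A_k$ formally as $a(x_1,\dots,x_k)$, and we write these maps as substitutions of words.

Put $\delta=\delta_j\in A_1$, so that $\delta(1)=e_j$. Write $\int dx\colon A_{k+1}\to A_k$ for the map $E_s$ which removes the sphere $x$. By Lemma 2.5 it is $A_k$-linear and commutes with substitutions in the other variables. Integrals over different variables commute.

For any word $u$ not involving $x$ we have
$$\int 1\,dx=e_{j-1},\qquad \int\delta(x^{-1}u)\,dx=\int\delta(ux)\,dx=1, \tag{A.3}$$
$$\delta(x^{-1}u)\,a(x,\dots)=\delta(x^{-1}u)\,a(u,\dots). \tag{A.4}$$
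The first identity in (A.3) is a case of (2.6). By (2.6) again, each of the other two integrals is the value of $Z$ on a manifold $(U^s)^t$, where $U$ thickens the remaining wedge. By Remark 2.8 this manifold is $U$, and $Z(U)=1$. Identity (A.4) is a case of (2.7).

*A category of kernels.* We use a construction similar to one in [HS]. Take objects $H^{\otimes k}$ for $k\ge0$, and set
$$\operatorname{Hom}(H^{\otimes k},H^{\otimes l})=A_{k+l},\qquad (b\circ a)(\mathbf x,\mathbf z)=\int a(\mathbf x,\mathbf y)\,b(\mathbf y,\mathbf z)\,d\mathbf y.$$
The tensor product of morphisms is multiplication in disjoint variables. The properties of the integral give associativity and the interchange law.

By (A.3) and (A.4), the kernel $\delta(x^{-1}y)$ is the identity of $H$. The same kernel serves as evaluation and coevaluation for a self-duality of $H$. Permutation of variables gives a symmetry. We have $A_0=\mathbb C$, and $\dim A_k$ grows at most exponentially by Lemma 2.10. So Theorem A.1 applies to the Cauchy completion. Let $\omega$ be the resulting functor.

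*The Hopf algebra.* To a homomorphism of free groups $x_i\mapsto u_i(\mathbf y)$ assign the kernel $\prod_i\delta(x_i^{-1}u_i(\mathbf y))$. Postcomposition with this kernel is substitution. So the assignment is a symmetric monoidal functor on finitely generated free groups under free product. It therefore makes $H$ a commutative Hopf algebra. Denote its unit, counit, and coproduct by $\eta$, $\varepsilon$, and $\Delta$.

Let $I\colon H\to\mathbf 1$ be the kernel $1\in A_1$, and regard $\delta$ as a morphism $\mathbf 1\to H$. The kernel of $\Delta$ is $\delta(x^{-1}y_1y_2)$. From (A.3) and (A.4) we obtain
$$(\mathrm{id}\otimes I)\Delta=\eta I,\qquad I\eta=e_{j-1},\qquad I\delta=1,\qquad \varepsilon\delta=e_j.$$
Also, multiplication by $\delta$ is the endomorphism $\delta\varepsilon$ of $H$, since $\delta(x^{-1}y)\delta(y)=\delta(x^{-1})\delta(y)$.

By Theorem A.2, the dual of $\omega(H)$ is $\mathbb C\Gamma\ltimes\Lambda V$. In this algebra $\omega(I)/e_{j-1}$ is an idempotent. It generates a one-sided ideal isomorphic to the trivial module. So the trivial module is projective, and it remains projective over $\Lambda V$. This forces $V=0$.

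Hence $\omega(H)$ is the algebra of functions on $\Gamma$. The function $\omega(\delta)$ is supported at the identity, and it is nonzero because $I\delta=1$. Its value at the identity is $e_j$, so $e_j\ne0$. ∎
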